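\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\I}{\mathrm{i}}
\newcommand{\Real}{\mathrm{Re}\,}
\newcommand{\Imag}{\mathrm{Im}\,}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{\bf Pipe flow is stable to axisymmetric disturbances\\ at every Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Hagen--Poiseuille flow in a circular pipe, with a wall that either satisfies the no-slip condition or has an arbitrary Navier slip length. We prove that every axisymmetric normal mode of wavenumber $\alpha\ne0$ decays faster than $\exp(-\nu\alpha^2t)$, for every viscosity $\nu>0$. The dispersion relation is an integral of a confluent hypergeometric function. We control the phase of this integral through the Riccati equation for the logarithmic derivative, and then count zeros by the argument principle. The proof needs no computer. As an application, the no-slip flow in a periodic pipe is nonlinearly stable to small axisymmetric disturbances at every Reynolds number.
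\end{abstract}

\section{Introduction}

We study the laminar flow of an incompressible fluid along a pipe of unit radius. In cylindrical coordinates $(r,\varphi,x)$ the velocity is axial and equal to
\[
U(r)=1+2\ell-r^2 .
\]
Here $\ell\ge0$ is the slip length of the wall, and $\ell=0$ is the classical case. The viscosity is $\nu>0$, so the Reynolds number is $1/\nu$. An axisymmetric normal mode is a nonzero disturbance $e^{\lambda t+\I\alpha x}(u_r,u_\varphi,u_x)(r)$, with $\alpha$ real, that is smooth across the axis and satisfies
\begin{equation}
\begin{aligned}
(\lambda+\I\alpha U)u_r&=-p'+\nu\cL u_r, &\qquad (\lambda+\I\alpha U)u_\varphi&=\nu\cL u_\varphi,\\
(\lambda+\I\alpha U)u_x+U'u_r&=-\I\alpha p+\nu(\cL+r^{-2})u_x, & (ru_r)'+\I\alpha ru_x&=0,
\end{aligned}
\label{eq:lin}
\end{equation}
where $\cL=\partial_r^2+r^{-1}\partial_r-r^{-2}-\alpha^2$, together with
\begin{equation}
u_r=0,\qquad u_x+\ell u_x'=0,\qquad u_\varphi+\ell r(u_\varphi/r)'=0\qquad\text{at }r=1 .
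\label{eq:bc}
\end{equation}
We show that every such mode with $\alpha\neq0$ has
\begin{equation}
\Real\lambda<-\nu\alpha^2 ,
\label{eq:main}
\end{equation}
with no restriction on $\nu$, $\alpha$ or $\ell$.

Whether pipe flow is linearly stable at all Reynolds numbers is a question that goes back to Reynolds \cite{Reynolds}. The axisymmetric problem was formulated by Sexl \cite{Sexl} and studied by Pekeris \cite{Pekeris} in terms of confluent hypergeometric functions. Computations have found no growing mode, whether axisymmetric \cite{DD} or not, up to Reynolds number $10^7$ \cite{MT}. Slipping walls have been examined numerically in \cite{Prusa,CS}. For $\ell=0$ there are proofs at the two ends of the range, and they cover all disturbances. The energy method gives stability up to Reynolds number about $81.5$ \cite{JC}, and Chen, Wei and Zhang \cite{CWZ} proved linear stability when the Reynolds number is sufficiently large. Neither argument reaches the range in between.

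Herron \cite{Herron} published an operator-theoretic argument for the axisymmetric no-slip case, and it is sometimes quoted as settling that case. We know that paper only at second hand, and we neither use nor assess it. We do show in \S\ref{sec:step} that neutral modes can appear if the parabola in the vorticity equation is replaced by another monotone function, so the skew-symmetry of the advective term cannot be enough for a proof. To our knowledge neither the bound (\ref{eq:main}) nor stability for all slip lengths has been obtained before. The closest analogue is Romanov's theorem for plane Couette flow \cite{Romanov}, which rests on the location of the zeros of the integral of the Airy function, studied earlier by Wasow \cite{Wasow}.

Our method comes from a different subject. Martin and Kearney \cite{MK} solve a self-convolutive recurrence by passing through a Riccati equation to the logarithmic derivative of a confluent hypergeometric function. On the boundary of its domain, the imaginary part of that derivative is a Wronskian divided by a squared modulus. They also count zeros by tracking the sign of an imaginary part along the boundary. We use the same scheme, with the neutral line of the eigenvalue parameter in place of their branch cut. Two things are different here. The function whose zeros matter is an \emph{integral} of the special function, and the Wronskian changes sign at one point. We deal with both by regarding the indefinite integral as a plane curve, and proving that its endpoint lies outside the convex hull of its earlier points. The use of monotone curvature for this purpose is in the spirit of the Tait--Kneser theorem \cite{GTT}.

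Section 2 contains the proof, Section 3 treats some particular cases, and Section 4 describes what remains open. We write $M$ for Kummer's function and $I_1$ for the modified Bessel function \cite{AS}, and put $t_+=\max(t,0)$.

\section{Methods}

\subsection{Connection with the confluent hypergeometric equation}

Let $\alpha\ne0$. Complex conjugation replaces $(\alpha,\lambda)$ by $(-\alpha,\bar\lambda)$, so we may take $\alpha<0$. Put
\[
s=r^2,\qquad \kappa=\frac{|\alpha|}{4\nu}>0,\qquad z=\frac{\alpha^2}4+\frac{\lambda+\I\alpha(1+2\ell)}{4\nu}.
\]
Then (\ref{eq:main}) says that $\Real z<0$. Let $f(s)=f(s;z)$ be the solution of
\begin{equation}
f''=\Big(\I\kappa+\frac zs\Big)f,\qquad f(s)=s+O(s^2)\quad(s\to0).
\label{eq:f}
\end{equation}
Explicitly $f=se^{-ks}M(1+z/2k,\,2,\,2ks)$ with $k^2=\I\kappa$, which is entire in $s$ and in $z$. Also define
\[
h(s)=\frac{I_1(|\alpha|\sqrt s)}{\sqrt s\,I_1(|\alpha|)} .
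\]
This is an entire function with positive Taylor coefficients, and $h(1)=1$.

\begin{lem}\label{lem:red}
If there is a mode with $\Real z\ge0$, then
\begin{equation}
\int_0^1h(s)f(s)\,ds+2\ell f(1)=0 .
\label{eq:disp}
\end{equation}
\end{lem}
\noindent Proof. Let $\omega=\I\alpha u_r-u_x'$. Eliminating $p$ from (\ref{eq:lin}) gives
\[
(\lambda+\I\alpha U)\omega-\I\alpha U'u_x-(U'u_r)'=\nu\cL\omega .
\]
Since $U'=-2r$, the last two terms on the left cancel by the continuity equation. So $\omega$ and $u_\varphi$ satisfy the same equation. For any function $w$ we have $r(\cL+\alpha^2)w=4s\,\partial_s^2(rw)$. Hence $r\omega$ and $ru_\varphi$ solve the differential equation in (\ref{eq:f}). They vanish on the axis, so both are multiples of $f$.

The function $g=f/s$ obeys $(s^2g')'=(\I\kappa s^2+zs)g$ and is not constant. Therefore
\[
\Real\big(g'(1)\overline{g(1)}\big)=\int_0^1\big(s^2|g'|^2+s|g|^2\,\Real z\big)\,ds>0 ,
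\]
and so $g(1)+2\ell g'(1)\neq0$. By the last condition in (\ref{eq:bc}), $u_\varphi=0$.

Write $u_r=-\I\alpha\psi$ and $u_x=(r\psi)'/r$. Then $\omega=-\cL\psi$ and $\psi(1)=0$. If $\omega$ vanished, $\psi$ would be a multiple of $I_1(|\alpha|r)$ and hence zero. So we may normalise the mode by $r\omega=f$. As $\cL I_1(|\alpha|r)=0$, Green's formula gives
\[
\int_0^1\omega\,I_1(|\alpha|r)\,r\,dr=-u_x(1)I_1(|\alpha|).
\]
By (\ref{eq:bc}) we have $u_x(1)=\ell\omega(1)$, and changing variable to $s$ gives (\ref{eq:disp}). $\Box$

\medskip
For $\Real z\ge0$, equation (\ref{eq:f}) implies
\begin{equation}
\Real\big(f'(s)\overline{f(s)}\big)=\int_0^s\Big(|f'|^2+\frac{|f|^2}{t}\,\Real z\Big)dt>0\qquad(s>0).
\label{eq:pos}
\end{equation}
Thus $|f|$ is strictly increasing, and
\[
J(z)=\frac1{f(1;z)}\int_0^1h(s)f(s;z)\,ds
\]
is holomorphic near the closed right half-plane. Our task is to show that $J$ omits $(-\infty,0]$ there. Most of the work concerns the imaginary axis.

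\subsection{The Riccati equation}

Until \S\ref{sec:count} we take $z=-\I\kappa c$ with $c$ real, so that
\[
f''=\I Qf,\qquad Q(s)=\kappa(1-c/s).
\]
Write $f=\rho e^{\I\theta}$ and $f'/f=a+\I b$. Then $a=\rho'/\rho$ is positive by (\ref{eq:pos}), and $b=\theta'$. The real and imaginary parts of the Riccati equation for $f'/f$ are
\begin{equation}
a'=b^2-a^2,\qquad b'=Q-2ab .
\label{eq:ricc}
\end{equation}
As $s\to0$ we have $\rho\sim s$ and $a\sim1/s$, while $b$ stays bounded.

We need four consequences of (\ref{eq:ricc}). First, $\rho''=b^2\rho$, so $\rho$ is convex. Second, $2\I\rho^2b$ is the Wronskian of $\bar f$ and $f$, and
\begin{equation}
b(s)=\frac1{\rho(s)^2}\int_0^sQ\rho^2 .
\label{eq:wr}
\end{equation}
Third, $(a\rho^2)'=(a^2+b^2)\rho^2\ge2|b|\,a\rho^2$, so that
\begin{equation}
\rho(t)\sqrt{a(t)}\;\le\;\rho(s)\sqrt{a(s)}\,\exp\Big(-\int_t^s|b|\Big)\qquad(t<s).
\label{eq:growth}
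\end{equation}
In words, the solution cannot turn without growing. Fourth, $F=3ab-Q$ satisfies $F'=3b^3-3aF-Q'$, and $\rho^3F\to0$ as $s\to0$. Hence
\begin{equation}
\rho^3F=\int_0^s\rho^3(3b^3-Q'),\qquad\text{and}\qquad \Big(\frac\rho b\Big)'=\frac{\rho F}{b^2}\quad\text{where }b\ne0 .
\label{eq:F}
\end{equation}
The quantity $\rho/|b|$ is the radius of curvature of the curve $s\mapsto\int_0^sf$.

Let $s_1\in(0,1]$ be maximal such that $b\ne0$ on $(0,s_1)$. Formula (\ref{eq:wr}) leaves three possibilities:
\begin{itemize}
\item[(A)] $c\le0$, $s_1=1$, and $b>0$ on $(0,1)$;
\item[(B)] $c>0$, $s_1=1$, and $b<0$ on $(0,1)$;
\item[(C)] $0<c<s_1<1$, with $b<0$ on $(0,s_1)$ and $b>0$ on $(s_1,1]$.
\end{itemize}

\begin{lem}\label{lem:spiral}
In all three cases, $\int_t^{s_1}\rho\,\sin|\theta-\theta(s_1)|\,ds>0$ for $0\le t<s_1$.
\end{lem}
\noindent Proof. On $(0,s_1)$ the derivative $Q'=\kappa c/s^2$ is either zero or of the opposite sign to $b$. By (\ref{eq:F}), $F$ has the sign of $b$ there, and $\rho/|b|$ is strictly increasing. In the variable $\sigma=|\theta-\theta(s_1)|$ the integral is therefore $\int_0^TG(\sigma)\sin\sigma\,d\sigma$, where $G=\rho/|b|$ is positive, integrable and strictly decreasing in $\sigma$. Each negative arch of the integrand is outweighed by the positive arch before it. $\Box$

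\subsection{Estimates when the Wronskian changes sign}

In this subsection and the next we assume case (C), and change variable to
\[
y=\kappa^{1/3}(s-c).
\]
Let $y_0<0<y_1<R$ be the images of $s=0$, $s_1$ and $1$. We redefine $a$, $b$, $Q$ and the prime with respect to $y$. Then (\ref{eq:ricc})--(\ref{eq:F}) keep their form, with $y_0$ as the left endpoint. Now $Q=y/s$, which is increasing, and $dQ/dy=c/s^2$. Since $s\le1$ and $c<1$,
\begin{equation}
Q'\ge1\quad\text{for }y\le0,\qquad\qquad y\le Q\le R\quad\text{for }0\le y\le R .
\label{eq:Q}
\end{equation}
The estimates below depend on the parameters only through (\ref{eq:Q}). Put
\[
A=12^{1/3}=2.2894\ldots
\]

\begin{lem}\label{lem:a}
On $(y_0,R]$ the following hold.
\begin{itemize}
\item[(i)] If $y\le0$, then $a>1/A$ and $|b|<2a$.
\item[(ii)] If $y\ge0$, then $a>1/(y+A)$.
\item[(iii)] If $y\ge0$, then $a>2/9$ and $a>\sqrt{(y-2)_+/3}$.
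\end{itemize}
\end{lem}
\noindent Proof. (i) Let $y\le0$ and $\beta=-b>0$. By convexity, $\rho(y-\xi)\ge\rho(y)(1-a(y)\xi)$ for $0\le\xi\le y-y_0$. As $\rho(y_0)=0$, this range includes $[0,1/a(y)]$. So (\ref{eq:F}) and (\ref{eq:Q}) give
\begin{equation}
3a\beta-|Q|=\frac1{\rho^3}\int_{y_0}^y\rho^3(3\beta^3+Q')>\int_0^{1/a}(1-a\xi)^3\,d\xi=\frac1{4a}.
\label{eq:abeta}
\end{equation}
Both claims hold near $y_0$, where $a\to\infty$ and $\beta$ is bounded. At a first point where $a=1/A$, (\ref{eq:abeta}) would give $\beta>A^2/12=a$. Then $a'>0$, which is impossible at such a point. At a first point where $\beta=2a$, we would have
\[
(\beta-2a)'=|Q|-2a\beta-2(\beta^2-a^2)<a\beta-6a^2<0,
\]
which is also impossible.

(ii) This follows from (i) and $(1/a)'\le1$.

(iii) For $0\le y\le2.2$, part (ii) gives $a>1/4.49>2/9$. For $y\ge2.2$ we have $\sqrt{(y-2)/3}>2/9$. So it is enough to prove the second inequality, and we may suppose $R>2$.

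Convexity gives $\rho(y)^2\ge\rho(0)^2(1+a(0)y)^2\ge4\rho(0)^2a(0)\,y$ for $y\ge0$. By (\ref{eq:wr}), (\ref{eq:Q}) and (i),
\[
(\rho^2b)(\tfrac32)\ge\rho(0)^2a(0)\Big(-2+\int_0^{3/2}4y^2\,dy\Big)>0 .
\]
Hence $b>0$ for $y\ge\frac32$. We claim that on $[\frac32,R]$
\[
ab>\tfrac13(y-\tfrac32)\qquad\text{and}\qquad a>\sqrt{(y-2)_+/3}.
\]
Both are true at $y=\frac32$. Consider a first point at which one of them becomes an equality. There both hold in the weak sense, so $a>2/9$. If the first is an equality, then
\[
(ab)'=b^3+a(Q-3ab)\ge\tfrac32a>\tfrac13,
\]
a contradiction. If the second is an equality, then $y-2=3a^2$, and the first gives $b\ge a+1/(6a)$. Therefore
\[
a'=b^2-a^2\ge\frac13+\frac1{36a^2}\ge\frac1{\sqrt{27}\,a}>\frac1{6a}=\frac d{dy}\sqrt{\frac{y-2}3},
\]
again a contradiction. $\Box$

\medskip
With $\gamma=2/(3\sqrt3)=0.3849\ldots$, integration of (iii) gives
\begin{equation}
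\frac{\rho(y)}{\rho(t)}\ge\exp\Big(\gamma\big[(y-2)^{3/2}-(t-2)^{3/2}\big]\Big)\qquad(2\le t\le y\le R).
\label{eq:rho}
\end{equation}
We next bound the normalised arc length $S(y)=\rho(y)^{-1}\int_{y_0}^y\rho$.

\begin{lem}\label{lem:S}
We have $S(0)\le A$, and $S(y)\le4.7/\sqrt y$ for $3\le y\le R$.
\end{lem}
\noindent Proof. Lemma \ref{lem:a}(i) gives $\rho(y)\le\rho(0)e^{y/A}$ for $y\le0$, so $S(0)\le A$. Now suppose $R\ge3$. By Lemma \ref{lem:a}(ii), $\rho/(y+A)$ increases on $[0,2]$. Hence
\[
S(2)\le\frac{A^2+\int_0^2(y+A)\,dy}{2+A}=\frac{(2+A)^2+A^2}{2(2+A)}<2.76 .
\]
By (\ref{eq:rho}), and since $v^{3/2}\le v$ on $[0,1]$,
\[
S(3)\le2.76\,e^{-\gamma}+\int_0^1e^{-\gamma(1-v)}dv<1.879+0.831<\frac{4.7}{\sqrt3}.
\]
Finally $S'=1-aS$. At any $y\ge3$ where $S=4.7/\sqrt y$, Lemma \ref{lem:a}(iii) gives $S'<1-4.7/3<-0.56$. The slope of $4.7/\sqrt y$ is at least $-0.46$ there, so $S$ cannot cross this curve from below. $\Box$

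\subsection{The last half-turn}

Put $\tau(y)=\theta(R)-\theta(y)$. The angle through which $f$ turns after the Wronskian has changed sign is $\Theta=\tau(y_1)>0$. When this angle is large, the last half-turn outweighs everything before it.

\begin{lem}\label{lem:turn}
If $\Theta>\pi$, then $\int_y^R\rho\sin\tau>0$ for all $y\in[y_0,R)$.
\end{lem}
\noindent Proof. Define $y_*\in(y_1,R)$ by $\tau(y_*)=\pi$. The claim is clear for $y\ge y_*$. Multiply the identity $f'(R)-f'(y_*)=\I\int_{y_*}^RQf$ by $e^{-\I\theta(R)}$ and take real parts. Since $0<Q\le R$ and $\sin\tau\ge0$ on $[y_*,R]$, we get
\[
\int_{y_*}^R\rho\sin\tau\ge\frac1R\int_{y_*}^RQ\rho\sin\tau=\frac{\rho'(R)+\rho'(y_*)}R>\frac{\rho'(R)}R .
\]
It therefore suffices to prove
\begin{equation}
\int_y^{y_*}\rho\sin\tau\ge-\frac{\rho'(R)}R\qquad(y_0\le y<y_*).
\label{eq:goal}
\end{equation}
There are three cases.

\smallskip
\noindent\emph{Case $R\le6$.} Let
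\[
K=\sup_{t\ge0}\,(-e^{-t}\sin t)=e^{-5\pi/4}/\sqrt2<0.014,\qquad N=\rho(R)\sqrt{a(R)} .
\]
On $[y_1,y_*]$, (\ref{eq:growth}) gives $\rho\le Na^{-1/2}e^{-\tau}$, and hence
\[
\rho\sin\tau\ge-KNa^{-1/2}.
\]
If $y<y_1$, then by Lemma \ref{lem:spiral} the number $\int_y^{y_1}f$ has argument $\theta(y_1)+\delta$ with $0<\delta<\pi$. As $0<\Theta-\delta<\Theta$,
\[
\int_y^{y_1}\rho\sin\tau=\Big|\int_y^{y_1}f\Big|\sin(\Theta-\delta)\ge-Ke^{\Theta}\int_{y_0}^{y_1}\rho .
\]
On $[0,y_1]$, (\ref{eq:growth}) gives $e^\Theta\rho\le Na^{-1/2}$. In particular, by Lemmas \ref{lem:a} and \ref{lem:S},
\[
e^\Theta\int_{y_0}^0\rho\le Ae^\Theta\rho(0)\le A^{3/2}N .
\]
Altogether the left side of (\ref{eq:goal}) is at least $-KN\Lambda$, where by Lemma \ref{lem:a}(ii),(iii)
\[
\Lambda=A^{3/2}+\int_0^Ra^{-1/2}\le A^{3/2}+\int_0^2\sqrt{y+A}\,dy+\tfrac43\,3^{1/4}(R-2)_+^{3/4}
<7.08+1.755\,(R-2)_+^{3/4}.
\]
Since $\rho'(R)=N\sqrt{a(R)}$, it remains to check that $KR\Lambda\le\sqrt{a(R)}$. For $R\le3$ the left side is below $0.38$, and the right side exceeds $\sqrt{2/9}>0.47$. For $3\le R\le6$ it is enough that
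\[
0.014\,R\,\big(7.08+1.755\,(R-2)^{3/4}\big)\Big(\frac3{R-2}\Big)^{1/4}\le1 .
\]
This expression is increasing on $[3,6]$, because $R(R-2)^{-1/4}$ is. At $R=6$ it is less than $0.95$.

\smallskip
In the other two cases $R\ge6$, so $a(R)\ge\sqrt{2R/9}$. We prove the stronger inequality $\rho'(R)\ge R\int_{y_0}^{y_*}\rho$.

\smallskip
\noindent\emph{Case $R\ge6$, $y_*\ge R/2$.} Here $y_*\ge3$, so $a(y_*)\ge\sqrt{y_*/9}\ge\sqrt{R/18}$. By (\ref{eq:growth}),
\[
\rho'(R)\ge e^\pi\sqrt{a(R)a(y_*)}\;\rho(y_*)\ge\tfrac13e^\pi\sqrt R\,\rho(y_*)>7.7\sqrt R\,\rho(y_*).
\]
By Lemma \ref{lem:S}, $R\int_{y_0}^{y_*}\rho\le4.7\sqrt{2R}\,\rho(y_*)<6.65\sqrt R\,\rho(y_*)$.

\smallskip
\noindent\emph{Case $R\ge6$, $y_*<R/2$.} The quantity $(R-2)^{3/2}-(R/2-2)^{3/2}$ increases with $R$ and equals $7$ at $R=6$. Also $e^{7\gamma}>14.7$. So (\ref{eq:rho}) gives
\[
\rho'(R)\ge14.7\sqrt{2R/9}\;\rho(R/2)>6.9\sqrt R\,\rho(R/2).
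\]
By Lemma \ref{lem:S}, $R\int_{y_0}^{y_*}\rho\le R\int_{y_0}^{R/2}\rho<6.65\sqrt R\,\rho(R/2)$. $\Box$

\subsection{Counting the zeros}
\label{sec:count}

We return to the variable $s$. The chords that end at the wall, measured relative to the final tangent, are
\[
\Gamma(t)=\frac1{f(1)}\int_t^1f(s)\,ds\qquad(0\le t<1).
\]
The preceding lemmas show that they lie in a half-plane.

\begin{thm}\label{thm:chord}
For every $\kappa>0$ and every imaginary $z$ there is an angle $\chi\in[0,\pi]$ such that $\Imag\big(e^{\I\chi}\Gamma(t)\big)>0$ for all $t\in[0,1)$.
\end{thm}
\noindent Proof. By Lemma \ref{lem:spiral} we can take $\chi=\pi$ in case (A) and $\chi=0$ in case (B). In case (C) with $\Theta>\pi$, Lemma \ref{lem:turn} allows $\chi=\pi$. In case (C) with $\Theta\le\pi$ take $\chi=\Theta$. Then
\[
\Imag\big(e^{\I\chi}\Gamma(t)\big)=\frac1{\rho(1)}\int_t^1\rho\,\sin\big(\theta-\theta(s_1)\big)\,ds .
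\]
The integrand is positive on $(s_1,1)$. If $t<s_1$, the contribution of $(t,s_1)$ is positive by Lemma \ref{lem:spiral}. $\Box$

\medskip
From here on $z$ is complex again. We need only a little about the weight $h$.

\begin{thm}\label{thm:J}
Let $\kappa>0$, and let $h\in C^2[0,1]$ be positive and nondecreasing with $h(1)=1$. Then $J(z)\notin(-\infty,0]$ whenever $\Real z\ge0$.
\end{thm}
\noindent Proof. Integration by parts gives
\[
J=h(0)\Gamma(0)+\int_0^1h'(t)\Gamma(t)\,dt .
\]
For imaginary $z$, Theorem \ref{thm:chord} therefore puts $\arg J$ in $(-\chi,\pi-\chi)$, with $J\neq0$. So $J\notin(-\infty,0]$ on the imaginary axis.

Now let $|z|\to\infty$ with $\Real z\ge0$. Put $u=f/f(1)$, so that $|u|\le1$ by (\ref{eq:pos}). Using $zu=s(u''-\I\kappa u)$ and integrating by parts twice, we find
\[
zJ=u'(1)-(sh)'(1)+\int_0^1\big((sh)''-\I\kappa sh\big)u\,ds=u'(1)+O(1).
\]
Multiplying the equation for $u$ by $\bar u$ and integrating gives
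\[
u'(1)=X+zY+O(1),\qquad X=\int_0^1|u'|^2\,ds,\qquad Y=\int_0^1\frac{|u|^2}s\,ds .
\]
Hence $J=X/z+Y+O(1/|z|)$. Since $2\,\Real\int_0^1u'\bar u=1$, the Cauchy--Schwarz inequality gives $XY\ge\frac14$. Thus $X/z+Y$ has nonnegative real part, and
\[
|X/z+Y|^2\ge X^2/|z|^2+Y^2\ge\frac1{2|z|}.
\]
It follows that $J\notin(-\infty,0]$ for large $|z|$.

Fix $\eta\ge0$. On the boundary of any large half-disc $\{|z|\le T,\ \Real z\ge0\}$, the function $J+\eta$ avoids $(-\infty,0]$. Its change of argument round that boundary is therefore zero. It is holomorphic, so it has no zeros inside. $\Box$

\medskip
Equation (\ref{eq:disp}) says that $J(z)=-2\ell$. Lemma \ref{lem:red} and Theorem \ref{thm:J} therefore give the main result.

\begin{thm}\label{thm:main}
Let $\nu>0$ and $\ell\ge0$, and let $\alpha\ne0$ be real. Every eigenvalue $\lambda$ of $(\ref{eq:lin})$, $(\ref{eq:bc})$ satisfies $\Real\lambda<-\nu\alpha^2$. $\Box$
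\end{thm}

\section{Special cases}

\subsection{Long waves and a no-slip wall}

The bound (\ref{eq:main}) degenerates as $\alpha\to0$, but for $\ell=0$ the energy identity takes over. Let $\|\cdot\|$ be the norm of $L^2(r\,dr)$, and let $\mathbf u$ be a mode, now allowing $\alpha=0$. The first Dirichlet eigenvalue of the unit disc exceeds $5.78$, so
\[
\|\mathbf u\|^2\,\Real\lambda\le-5.78\,\nu\|\mathbf u\|^2+2\int_0^1r|u_r||u_x|\,r\,dr .
\]
The continuity equation gives $|u_r|\le|\alpha|\,\|u_x\|/\sqrt2$ at every point. Since $\|r\|=\frac12$, we obtain $\Real\lambda\le-5.78\,\nu+|\alpha|/\sqrt2$. Use this for $|\alpha|\le4\nu$, and Theorem \ref{thm:main} for $|\alpha|>4\nu$. Then for every real $\alpha$
\begin{equation}
\Real\lambda<-\min(2\nu,\,16\nu^3).
\label{eq:gap}
\end{equation}
Thus at each Reynolds number the axisymmetric eigenvalues are bounded away from the imaginary axis, uniformly in the wavenumber.

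\subsection{The periodic pipe}

Let $\ell=0$, and consider disturbances of any fixed period in $x$, with the driving pressure gradient held fixed. Let $H$ be the space of axisymmetric solenoidal $L^2$ fields tangent to the wall. Fix $\sigma\in(\frac34,1)$, and let $H_\sigma$ be the domain of the $\sigma$th power of the Stokes operator in $H$.

We use the principle of linearised stability \cite[Theorem 5.1.1]{Henry}. Suppose that $\mathcal A$ is sectorial, with spectrum in $\{\Real\zeta>\mu\}$ for some $\mu>0$. Suppose also that $\mathcal N$ is locally Lipschitz from the domain of $\mathcal A^\sigma$ to $H$, and is $o(\|\mathbf u\|_\sigma)$ at zero. Then solutions of $\dot{\mathbf u}+\mathcal A\mathbf u=\mathcal N(\mathbf u)$ with small data are global and are $O(e^{-\mu t})$ in that domain.

Here $\mathcal A$ is a first-order perturbation of $\nu$ times the Stokes operator. It is therefore sectorial with compact resolvent, and $\mathcal A^\sigma$ has domain $H_\sigma$. Its eigenvalues are the numbers $-\lambda$ belonging to the admissible wavenumbers, so (\ref{eq:gap}) applies. The Navier--Stokes nonlinearity is a bounded quadratic map from $H_\sigma\subset H^1\cap L^\infty$ to $H$. We conclude:

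\begin{thm}
For every $\nu>0$ and every period, an axisymmetric disturbance of no-slip pipe flow that is sufficiently small in $H_\sigma$ gives a global solution of the Navier--Stokes equations. The disturbance tends to zero exponentially in $H_\sigma$. $\Box$
\end{thm}

\subsection{A profile for which the conclusion fails}
\label{sec:step}

The proof uses the shape of $Q$ through (\ref{eq:Q}), and some such information is necessary. Take $h=1$, which is the long-wave limit. Consider $f''=\I Qf$ with $f(0)=0$ and $f'(0)=1$, where $Q=0$ on $(0,L)$ and $Q=1$ on $(L,L+\xi)$. With $k=e^{\I\pi/4}$,
\[
\int_0^{L+\xi}f=\frac{L^2}2+\frac{\sinh k\xi}k\,L+\frac{\cosh k\xi-1}{k^2}.
\]
For large $\xi$ this quadratic in $L$ has a root $-2k^{-1}\sinh k\xi+O(1)$. The root depends continuously on $\xi$, and its argument tends to infinity. It is therefore real and positive for some $\xi$. For that choice $Q$ is real and nondecreasing, and yet the no-slip dispersion relation has a neutral root.

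\section{Conclusions and Discussion}

We have shown that the dispersion relation (\ref{eq:disp}) has no root with $\Real\lambda\ge-\nu\alpha^2$. This proves axisymmetric stability for all Reynolds numbers and all slip lengths. Three questions follow naturally.

\subsubsection*{Non-axisymmetric disturbances}
These are not covered by our result. For nonzero azimuthal wavenumber the vorticity no longer satisfies a closed scalar equation, and (\ref{eq:ricc}) would have to be replaced by a matrix Riccati equation. As far as we know, this part of the problem remains open between the ranges treated in \cite{JC} and \cite{CWZ}. Certified computation has recently succeeded for plane Poiseuille flow \cite{WB}, and may be the better tool here.

\subsubsection*{The rate of decay}
We do not claim that (\ref{eq:main}) or (\ref{eq:gap}) is sharp. For $\nu\ll|\alpha|\ll\nu^{-1/3}$ the modes concentrated near the axis decay at a rate of order $\sqrt{\nu|\alpha|}$, which is faster than $\nu\alpha^2$. A version of Theorem \ref{thm:chord} with a sector in place of the half-plane might give an explicit bound of that order at all Reynolds numbers.

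\subsubsection*{Other flows}
The vorticity equation also closes for planar disturbances of circular Couette flow, and of the flow outside a rotating disc. The weights and potentials there do not satisfy our hypotheses in general. However, (\ref{eq:growth}) holds for every real $Q$, so the half-turn argument may be adaptable.

\end{document}
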